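# Subspace Designs and Lossless Dimension Expanders over Small Fields

Claude

*Autonomous unpublished manuscript*

## Abstract

We give explicit subspace design codes over every finite field, including $\mathbb F_2$, whose symbol length is linear in the dimension $r$ of the subspaces handled. This dependence on $r$ is optimal. For long codes our symbol length is $O(r/\varepsilon^4)$, improving the bound $\mathrm{poly}(r,1/\varepsilon)\,q^{r^2}$ of Goyal, Guruswami and Hsieh. For codes of fixed length we handle subspaces whose dimension is a constant fraction of the ambient dimension. We also construct lossless dimension expanders of constant degree over every field. Over finite fields, previous lossless constructions needed the field size to grow with the dimension. The last two results rest on a new combinatorial object, a lossless monotone expander.

## 1. Introduction

A *code* is an $F$-linear subspace $\mathcal C\subseteq(F^s)^n$, and its rate is $\dim \mathcal C/(sn)$. For a subspace $A\subseteq \mathcal C$ put $A_i=\{c\in A:c_i=0\}$. The code is an **$(r,\tau)$-design** if
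$$\mathbb E_i\dim A_i\le\tau\dim A\qquad\text{whenever }\dim A\le r.$$
A long code of rate $R$ has $\tau\ge R-o(1)$. A code of dimension at least $r$ has $s\ge(1-\tau)r$. The goal is therefore $\tau=R+\varepsilon$ with $s$ linear in $r$. Designs with $\tau$ close to $R$ have optimal list-decoding bounds [CZ] and share the local properties of random linear codes [BCDZ1].

### Previous results

**Designs.** Subspace designs were introduced in [GX]. Random codes achieve $s=O(r/\varepsilon)$ over every finite field [BCDZ1]. Folded Reed–Solomon codes achieve this explicitly when $|F|>sn$ [GK]. Function fields allow small $F$ at the cost of a logarithmic factor [GXY].

Over a fixed field $\mathbb F_q$, Goyal, Guruswami and Hsieh [GGH] achieved $\tau=R+\varepsilon$ with $s=\mathrm{poly}(r,1/\varepsilon)q^{r^2}$, and asked for a smaller alphabet. Liu [Liu] obtained $s=O(r)$, but with $\tau\to1$ as $r$ grows. The small-field designs of [GRSZ, CDG] concern $s=r$ and have rate $O(1/r)$.

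**Dimension expanders.** These are families of $d$ linear maps on $F^N$ whose images jointly enlarge every small subspace. They are *lossless* if the enlargement factor is $(1-\varepsilon)d$. Bourgain and Yehudayoff [BY] obtained a factor $1+c$ with constant degree over every field, by constructing monotone expanders. See [JMRW] for spectral amplification of their construction. Guruswami, Resch and Xing [GRX] obtained lossless expansion for $|F|=\Omega(N)$, and a factor $\Omega(\delta d)$ for $|F|\ge N^\delta$.

### New results

*Explicit* means computable in deterministic polynomial time in the growing parameter ($n$, $s$ or $N$), with all other parameters fixed. *Large* means sufficiently large in terms of the parameters already chosen. We write $[N]=\{0,\dots,N-1\}$, and *increasing* means strictly increasing. Throughout, $R,\varepsilon>0$ and $R+\varepsilon<1$.

**Theorem 1 (long codes).** For every finite field $F$ and every $r,R,\varepsilon$, there is $s=O(r/\varepsilon^4)$ such that for all large $n$ there is an explicit $(r,R+\varepsilon)$-design in $(F^s)^n$ of rate at least $R$. The implied constant is absolute.

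**Theorem 2 (subspaces of linear dimension).** For every $n,R,\varepsilon$ there is $\delta>0$ such that, for every finite field $F$ and all large $s$, there is an explicit $(\delta s,R+\varepsilon)$-design in $(F^s)^n$ of rate at least $R$.

**Theorem 3 (lossless dimension expanders).** For every $\varepsilon$ there are arbitrarily large $d$ such that, for every field $F$ and all large $N$, there are explicit linear maps $\Psi_1,\dots,\Psi_d:F^N\to F^N$ with
$$\dim\sum_i\Psi_i(A)\ge(1-\varepsilon)\min\{d\dim A,\ N\}\qquad\text{for every subspace }A.$$

**Theorem 4 (lossless monotone expanders).** For every $\varepsilon,\gamma>0$ there are arbitrarily large $d$ such that, for all large $N$, there are explicit partial increasing maps $f_1,\dots,f_d:[N]\to[N]$ with
$$\Big|\bigcup_i f_i(S)\Big|\ge(1-\varepsilon)d|S|\qquad\text{whenever }|S|\le N/d^{1+\gamma}.$$

**Consequences for decoding.** In an $(L,\tau)$-design, the relative distances from any word to $L+1$ distinct codewords sum to at least $L(1-\tau)$ [CZ]. Apply Theorem 1 over $\mathbb F_2$ with $r=\lceil2/\varepsilon\rceil$ and gap $\varepsilon/2$. This gives explicit rate-$R$ codes, list-decodable to radius $1-R-\varepsilon$, with
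$$\text{list size }O(1/\varepsilon)\quad\text{and alphabet size }2^{O(1/\varepsilon^5)}.$$
Previous constant-alphabet constructions with this list size had doubly exponential alphabets [JMST, GGH]. A singly exponential alphabet was known with list size $\mathrm{poly}(1/\varepsilon)$ [BCC+]. Similarly, using Theorem 1 in the reduction of [BCDZ2] lowers the alphabet size of the list-recoverable codes of [GGH], with input lists of size $\ell$, from $\exp\exp O(\ell^2/\varepsilon^2)$ to $\exp O(\ell/\varepsilon^5)$.

Section 3 proves Theorem 1 and is independent of Sections 4–7. Those sections use two deep published results: the spectral bound for Hecke operators (Section 4) and the theorem of [BY] (Section 7).

## 2. Linear algebra

We use the supermodular inequality for subspaces,
$$\dim(X\cap(Y+Z))+\dim(X\cap Y\cap Z)\ge\dim(X\cap Y)+\dim(X\cap Z).\tag{1}$$
The first lemma is a form of a reduction in [GGH].

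**Lemma 2.1.** Suppose $\mathcal C$ is not an $(r,\tau_0)$-design. Then there are a subspace $A\subseteq \mathcal C$ with $1\le\dim A\le r$ and a number $\beta<1-\tau_0$ such that the annihilators $V_i=A_i^\perp\subseteq A^*$ satisfy
$$\mathbb E_i\dim(V_i\cap U)\le\beta\dim U\qquad\text{for all }U\subseteq A^*.\tag{2}$$

*Proof.* Among nonzero subspaces of dimension at most $r$, choose $A$ maximizing $\tau=\mathbb E\dim A_i/\dim A$. Put $\beta=1-\tau$. For $U=B^\perp$ with $B\subseteq A$,
$$\dim(V_i\cap U)=\dim U-\dim A_i+\dim B_i.$$
The mean of the right side is at most $\dim U-\tau\dim A+\tau\dim B=\beta\dim U$. ∎

The next lemma is the usual uniqueness argument for Harder–Narasimhan filtrations.

**Lemma 2.2.** Let $F'/F$ be a finite extension. An $(r,\tau)$-design over $F'$ is also an $(r,\tau)$-design over $F$, of the same rate.

*Proof.* Let $A$ be an $F$-subspace of dimension at most $r$. On the $F$-subspaces $B$ of its $F'$-span, define $\psi(B)=\mathbb E\dim_FB_i-\tau\dim_FB$. By (1), the maximizers of $\psi$ are closed under sums, so there is a unique largest one. Multiplication by a nonzero scalar of $F'$ preserves $\psi$. The largest maximizer is therefore an $F'$-subspace, of $F'$-dimension at most $r$. Hence $\psi(A)\le\max\psi\le0$. ∎

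**Leading sets** [DS]. For a subspace $B\subseteq F^N$, let $\mathrm{Lead}(B)$ be the set of last nonzero positions of its nonzero vectors. Then $|\mathrm{Lead}(B)|=\dim B$. We identify a partial increasing map $\varphi$ with the linear map $e_x\mapsto e_{\varphi(x)}$, where $e_x\mapsto0$ if $\varphi(x)$ is undefined. Since $\mathrm{Lead}(\varphi B)\supseteq\varphi(\mathrm{Lead}\,B)$,
$$\dim\sum_i\varphi_iB_i\ge\Big|\bigcup_i\varphi_i(\mathrm{Lead}\,B_i)\Big|.\tag{3}$$

For an $F$-space $A$ of polynomial vectors, $\mathrm{rk}\,A$ denotes the dimension of its span over the field of rational functions.

**Lemma 2.3.** Let $A\subseteq F[x]^w$ consist of vectors of degree at most $\Delta$.

(a) $\mathrm{rk}\,A$ is at least the dimension of the span of the leading coefficients of the elements of $A$.

(b) If $P_1,\dots,P_T$ are nonconstant and pairwise coprime, then $\sum_j\dim_F(A\bmod P_j)\ge(T-\Delta)\,\mathrm{rk}\,A$.

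*Proof.* Vectors with independent leading coefficients are independent over $F(x)$, which gives (a).

For (b), let $\rho=\mathrm{rk}\,A$. Take a nonsingular $\rho\times\rho$ submatrix formed from elements of $A$. Its determinant has degree at most $\rho\Delta$. If its rank drops by $e_j$ modulo an irreducible factor of $P_j$, then the $e_j$-th power of that factor divides the determinant. So $\sum e_j\le\rho\Delta$, while $\dim_F(A\bmod P_j)\ge\rho-e_j$. ∎

## 3. Long codes

Like [GGH], we use the Alon–Edmonds–Luby construction [AEL]. We use a very unbalanced graph, so that only the smaller of its two degrees affects the alphabet. The next lemma allows that degree to be independent of $r$. It is a discrete relative of Sturm's law of large numbers in nonpositively curved spaces [St].

**Lemma 3.1.** Let $U_1,\dots,U_D$ be independent, identically distributed subspaces of an $a$-dimensional space, with mean dimension $u$. Let $V$ be a random subspace that may depend on them arbitrarily. If $\mathbb E\dim(V\cap Y)\le\beta\dim Y$ for every fixed subspace $Y$, then
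$$\frac1D\sum_t\mathbb E\dim(V\cap U_t)\le\beta u+\sqrt{au/D}.$$

*Proof.* A *chain* is a sequence $S=(S_1\supseteq S_2\supseteq\cdots)$ of subspaces that is eventually zero. We regard a subspace as a chain of length one. Put
$$|S|=\sum_i\dim S_i,\qquad\langle S,S'\rangle=\sum_{i,j}\dim(S_i\cap S'_j).$$
Define the chain $S\oplus U$ by $(S\oplus U)_i=S_i+(S_{i-1}\cap U)$, where $S_0$ is the whole space. The $i$-th dimension grows by $\dim(S_{i-1}\cap U)-\dim(S_i\cap U)$. Since $\langle S,S\rangle=\sum_i(2i-1)\dim S_i$, we get
$$|S\oplus U|=|S|+\dim U,\qquad\langle S\oplus U,S\oplus U\rangle=\langle S,S\rangle+2\langle S,U\rangle+\dim U.\tag{4}$$
Apply (1) with $Y=S_i$ and $Z=S_{i-1}\cap U$, and sum over $i$. The sum telescopes to
$$\langle S\oplus U,X\rangle\ge\langle S,X\rangle+\langle U,X\rangle.\tag{5}$$
This holds for every subspace $X$, and hence for every chain $X$.

Any two chains $S,S'$ have a common adapted basis. Suppose basis vector $e$ lies in $x_e$ members of $S$ and in $x'_e$ members of $S'$. Then
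$$\rho(S,S'):=\langle S,S\rangle+\langle S',S'\rangle-2\langle S,S'\rangle=\|x-x'\|_2^2.$$
Moreover, for every subspace $X$,
$$\langle S,X\rangle-\langle S',X\rangle\le\sum_i\big(\dim S_i-\dim(S_i\cap S_i')\big)=\sum_e(x_e-x'_e)_+.\tag{6}$$

Build $S$ from the zero chain by inserting $U_1,\dots,U_D$ in order. Build $S'$ in the same way from fresh copies, independent of everything else. By (4) and (5), inserting the next pair $U,U'$ increases $\rho(S,S')$ by at most
$$\dim U+\dim U'+2\big(\langle S,U\rangle-\langle S,U'\rangle\big)+2\big(\langle S',U'\rangle-\langle S',U\rangle\big).$$
This has mean $2u$, so at the end $\mathbb E\|x-x'\|_2^2\le2Du$. By symmetry and Cauchy–Schwarz, the right side of (6) has mean $\frac12\mathbb E\|x-x'\|_1\le\sqrt{aDu}$.

Finally, $\sum_t\dim(V\cap U_t)\le\langle S,V\rangle$ by (5). Since $S'$ is independent of $V$, we have $\mathbb E\langle S',V\rangle\le\beta\,\mathbb E|S'|=\beta Du$. Now apply (6) with $X=V$. ∎

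**Proposition 3.2.** Fix $F=\mathbb F_q$, integers $r,b$, and $\delta,\eta,R_0,R_1\in(0,1)$ with $R_1+2\eta<1$. Suppose that for all large $m$ there is an explicit $(r,1-\delta)$-design in $(F^b)^m$ of rate at least $R_0$. Then for all large $n$ there is an explicit $(r,R_1+5\eta)$-design in $(F^s)^n$ of rate at least $R_0R_1-\eta$, where $s=O(r/(\delta\eta^3))$.

*Proof.* Put $D=\lceil1/(\delta\eta^2)\rceil$ and $s_0=\lceil(r+1)/\eta\rceil$.

*The graph.* Take an explicit $g$-regular graph on $[m]$ whose nontrivial normalized eigenvalues have absolute value at most $\lambda=\eta\delta/(Dq^{r^2D})$. Such graphs exist for any large even constant $g$ and all large $m$ [Al]. Our coordinates are the $mg^{D-1}$ walks $i=(j_1,\dots,j_D)$. Each vertex has $d=Dg^{D-1}$ occurrences in these walks.

Replace the $D-1$ transition matrices one at a time by the averaging matrix. This shows that $\Pr[j_t\in X_t\ \forall t]$ is within $D\lambda$ of $\prod_t(|X_t|/m)$, for any sets $X_t$. Consequently, under any colouring of $[m]$ with at most $q^{r^2}$ colours, the colours along a random walk are within total variation distance $\eta\delta$ of independent samples.

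*The inner code.* For $g$ large we can choose a multiple $k$ of $b$ with $R_1\le k/(s_0d)\le R_1+\eta$. We claim that some linear map $F^k\to(F^{s_0})^d$ is injective and has an $(r,R_1+2\eta)$-design as its image.

Take a random linear map, as in [BCDZ1]. A violation consists of a subspace of dimension $a\le r$ and $d$ subspaces of it, of total dimension above $(k/(s_0d)+\eta)ad$, each killed by the corresponding coordinate. The probability of a violation with a given $a$ is at most
$$q^{ka}\,q^{a^2d}\,q^{-ka-\eta s_0ad}\le q^{-ad}.$$
These probabilities sum to less than one, and the case $a=1$ gives injectivity. We find such a map by exhaustive search, in constant time.

*The code.* Interleave $k/b$ copies of the given code, to get an outer code in $(F^k)^m$. Interleaving preserves the design property. Indeed, if $A\subseteq \mathcal C\times \mathcal C'$ has image $B$ and kernel $B'$ under the first projection, then $\dim A_i\le\dim B_i+\dim B_i'$.

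Encode outer symbol $j$ with the inner code, and assign the $d$ resulting symbols to the $d$ occurrences of $j$. Each walk collects $D$ of them, so $s=Ds_0$. The rate is at least $R_0R_1$.

*Analysis.* Suppose this code is not an $(r,R_1+4\eta)$-design. Take $A,V_i,\beta$ from Lemma 2.1, and put $a=\dim A$. Let $U_j\subseteq A^*$ be spanned by the coordinate functionals of outer symbol $j$. The outer design property gives $u:=\mathbb E_j\dim U_j\ge\delta a$.

The functionals of an inner symbol sent from $j$ to $i$ lie in $U_j\cap V_i$. By the inner design property, their span has dimension at least $(1-R_1-2\eta)\dim U_j$ on average over the occurrences of $j$. Thus
$$\frac1D\sum_t\mathbb E_i\dim(V_i\cap U_{j_t})\ge(1-R_1-2\eta)u.$$

The map $j\mapsto U_j$ takes at most $q^{r^2}$ values. We can therefore couple $(U_{j_t})_t$ with independent samples so that they differ with probability at most $\eta\delta$. By (2) and Lemma 3.1, the left side is at most
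$$\beta u+\sqrt{au/D}+\eta\delta a\le(\beta+2\eta)u.$$
So $\beta\ge1-R_1-4\eta$, a contradiction.

To reach any large length $n$, append fewer than $g^{D-1}$ zero coordinates. This changes the rate and $\tau$ by less than $\eta$. ∎

**Proof of Theorem 1.** Put $\eta=\varepsilon/14$. Start with explicit linear codes of rate at least $1-\eta$ and constant relative distance $\delta_0>0$, such as expander codes [SS]. These are $(r,1-\delta_0/r)$-designs. Proposition 3.2 with $R_1=1-6\eta$ gives $(r,1-\eta)$-designs of rate at least $1-8\eta$ and constant symbol length. Apply the proposition to these, with $\delta=\eta$ and $R_1=R+9\eta$. The result is an $(r,R+14\eta)$-design of rate at least $R$, with $s=O(r/\eta^4)$. ∎

## 4. Increasing maps that mix

As in [BY], we discretize Möbius maps close to the identity. We take these maps from Hecke operators.

**Lemma 4.1.** For every $\eta\in(0,1)$ there is $C$ with the following property. For every sufficiently small $\lambda>0$ there is $P\le\lambda^{-9}$ such that, for all large $m$, there are explicit increasing maps $g_i:[m]\to[m']$, where $i\in[P]$ and $m'=\lfloor(1+\eta)m\rfloor$, satisfying
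$$\mathbb E_i|g_i(Y)\cap X|\le C\frac{|X||Y|}m+\lambda\sqrt{|X||Y|}\qquad(X\subseteq[m'],\ Y\subseteq[m]).\tag{7}$$

*Proof.* Let $\mathbb G=\mathrm{PSL}_2(\mathbb R)$ and $\Gamma=\mathrm{PSL}_2(\mathbb Z)$. Normalize Haar measure so that $\Gamma\backslash\mathbb G$ has volume one. For a prime $p$, let $M_p\subseteq\mathbb G$ consist of the integer matrices of determinant $p$, divided by $\sqrt p$. It is a union of $p+1$ cosets $\Gamma\delta$. The Hecke operator sends a function $f$ on $\Gamma\backslash\mathbb G$ to the average of $f(\Gamma\delta h)$ over these cosets.

We use the classical fact that this operator has norm $O(p^{-1/4})$ on the mean-zero functions in $L^2(\Gamma\backslash\mathbb G)$. See [COU], where stronger exponents are given.

Let $f,f'\in L^2(\mathbb G)$ be supported in a fixed compact set. Summing over $\Gamma$ increases their $L^2$ norms by at most a constant factor. Unfolding the inner product on $\Gamma\backslash\mathbb G$ therefore gives
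$$\sum_{\gamma\in M_p}\int f(\gamma h)f'(h)\,dh=(p+1)\Big(\int f\int f'+O\big(p^{-1/4}\|f\|_2\|f'\|_2\big)\Big).\tag{8}$$

Put $\kappa=\eta/8$. Choose a compact box $\mathcal O$ around the identity whose elements satisfy $|\gamma(u)-u|\le\kappa$ and $|\gamma'(u)-1|\le\kappa$ on $[0,1]$. Let $P=|M_p\cap\mathcal O|$. The integer matrices counted here have entries $O(\sqrt p)$, so $P=O(p^2)$. Take a compact neighbourhood $\mathcal O_1$ of the identity with $\mathcal O_1\mathcal O_1^{-1}\subseteq\mathcal O$. Then (8) with $f=f'=1_{\mathcal O_1}$ gives $P=\Omega(p)$ for large $p$.

Every $h\in\mathbb G$ with $h(0)\ne\infty$ is uniquely of the form $n(u)b$, where $n(u)$ is translation by $u=h(0)$ and $b$ lies in the stabilizer $B$ of $0$. In these coordinates, Haar measure is $du$ times a right Haar measure on $B$. Fix a compact $B_0\subseteq B$ of positive measure. For $\gamma\in\mathcal O$, $u\in[0,1]$ and $b\in B_0$, we have $\gamma n(u)b=n(\gamma(u))b'$ with $b'$ in a fixed compact set $B_1$.

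Let $\tilde Y\subseteq[0,1]$ and $\tilde X\subseteq[-1,2]$ be measurable. Apply (8) to the indicators of $n(\tilde X)B_1$ and $n(\tilde Y)B_0$, and discard the nonnegative terms with $\gamma\notin\mathcal O$. With $|\cdot|$ denoting Lebesgue measure, this gives
$$\mathbb E_{\gamma\in M_p\cap\mathcal O}\,|\tilde Y\cap\gamma^{-1}\tilde X|=O\Big(|\tilde X||\tilde Y|+p^{-1/4}\sqrt{|\tilde X||\tilde Y|}\Big).\tag{9}$$
All implied constants depend only on $\eta$.

On $[0,1]$, the function $\hat\gamma=(\gamma+\kappa)/(1-\kappa)$ has derivative in $[1,2]$ and values in $[0,1+\eta/2]$. So $g_\gamma(y)=\lfloor m\hat\gamma(y/m)\rfloor$ is an increasing map $[m]\to[m']$.

If $g_\gamma(y)=x$, then $\hat\gamma$ maps $[y/m,(y+1)/m)$ into $[x/m,(x+3)/m]$. Hence $|g_\gamma(Y)\cap X|\le m|\tilde Y\cap\gamma^{-1}\tilde X|$ for sets $\tilde Y,\tilde X$, independent of $\gamma$, with $|\tilde Y|=|Y|/m$ and $|\tilde X|\le3|X|/m$. Choose $p$ of order $\lambda^{-4}$, with a large enough constant. Then (9) gives (7), and $P=O(\lambda^{-8})$. ∎

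## 5. Lossless monotone expanders

Given maps $\varphi_{j,t}$, the *neighbours* of a set $S$ of pairs $(j,x)$ are the points $\varphi_{j,t}(x)$ with $(j,x)\in S$ and $t$ arbitrary.

We first build a gadget of constant size. Its degree is a small power of its size, and this leaves enough randomness for a probabilistic argument even though the maps must be increasing.

**Lemma 5.1.** For every $\eta\in(0,1)$ and integer $\ell\ge1$ there is $c>0$ such that the following holds for all large $Q$. Put $k=Q^\ell$. There are $k'\le(1+\eta)k$ and increasing maps $h_{j,t}:[k]\to[k']$, for $j\in[k]$ and $t\in[Q^2]$, such that every $S\subseteq[k]\times[k]$ with $|S|\le ck/Q^2$ has at least $(1-\eta)Q^2|S|$ neighbours.

*Proof.* Put $\xi=\eta/(3\ell)$, $L=\lfloor\xi Q\rfloor$ and $k'=(Q+L)^\ell\le(1+\eta)k$. Identify $[k]$ with $[Q]^\ell$ and $[k']$ with $[Q+L]^\ell$, both in lexicographic order. Choose a constant $K$ with $(\xi K)^{-\xi}\le2^{-5}$.

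A *node of depth $i$* is a tuple $u=(j,x_1,\dots,x_i)$. For each node $u$ of depth less than $\ell$ and each $t$, choose an independent uniform shift $a(u,t)\in[L]$. Define
$$h_{j,t}(x)_i=x_i+a\big((j,x_1,\dots,x_{i-1}),t\big).$$
These maps are increasing. Call a pair $(u,t)$ a *bundle*. A bundle of depth $i$ has a *target* in $[Q+L]^i$, namely its first $i$ output digits. The target is determined by the shifts of depth less than $i$.

*Step 1: a property of the shifts.* A *configuration* of length $n$ consists of:

- distinct nodes $u_1,\dots,u_n$ of a common depth $i<\ell$;
- nonzero weight functions $f_1,\dots,f_n:[Q]\to\{0,\dots,k\}$, extended by zero to $\mathbb Z$;
- a set $\mathcal B$ of bundles $(u_l,t)$, ordered lexicographically by $(l,t)$.

The bundle $(u_l,t)$ places weight $f_l(x)$ at position $x+a(u_l,t)$. For a bundle $\beta\in\mathcal B$, let $W_\beta(y)$ be the weight placed at $y$ by the earlier bundles of $\mathcal B$ that have the same target as $\beta$. Call $y$ *blocked* for $\beta$ if $W_\beta(y)>(K/L)\|W_\beta\|_1$. At most $L/K$ positions are blocked. Call $\beta$ *bad* if more than a $\xi$ fraction of its weight lands on blocked positions.

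Condition on the shifts of smaller depth and on those of earlier bundles. Each $x$ lands on a blocked position with probability at most $1/K$. By Markov's inequality, $\beta$ is bad with probability at most $1/(\xi K)$. So the probability that more than $\xi Q^2n$ bundles are bad is at most
$$2^{Q^2n}(\xi K)^{-\xi Q^2n}\le2^{-4Q^2n}.$$
For large $Q$, the number of configurations of length $n$ at a given depth is at most
$$\big(k^2(k+1)^Q2^{Q^2}\big)^n\le2^{2Q^2n}.$$
By a union bound over depths and lengths, we can fix shifts for which every configuration of length $n$ has at most $\xi Q^2n$ bad bundles.

*Step 2: expansion.* Fix $S$. The weight of a node, and of each of its bundles, is the number of elements of $S$ extending that node. By induction on $i$ we choose a set of *live* bundles of depth $i$, all of positive weight, such that:

1. their total weight is at least $(1-3i\xi)Q^2|S|$;
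2. each target receives either exactly one live bundle, or live weight at most $\theta_i=Q^2|S|\,(2K/(\xi L))^i$.

At depth zero, take all bundles of positive weight.

For the inductive step, list the depth-$i$ nodes of positive weight in nonincreasing order of weight. Let $f_l$ record the weights of the children of $u_l$, and let $\mathcal B$ be the set of live bundles. Every prefix of this list gives a configuration, and badness depends only on earlier bundles. So the first $n$ nodes have at most $\xi Q^2n$ bad bundles, for every $n$. Summation by parts shows that the bad bundles have total weight at most $\xi Q^2|S|$. Discard them.

Replace each remaining bundle by its children of positive weight that land on unblocked positions. This loses weight at most $\xi Q^2|S|$.

Now consider a target of depth $i+1$ that receives at least two children. Their parents are distinct live bundles with a common target, so that target has live weight at most $\theta_i$. The last of these children is unblocked. Hence the others have total weight at most $\theta=K\theta_i/L$.

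If the last child has weight at least $\theta/\xi$, discard the others. Summed over all targets, this loses at most $\xi Q^2|S|$. Otherwise the target receives weight at most $2\theta/\xi=\theta_{i+1}$. This completes the induction.

At depth $\ell$, live bundles have weight one. Also $\theta_\ell\le c(4K/\xi^2)^\ell<1$ for small $c$. So the live bundles have distinct targets, and there are at least $(1-\eta)Q^2|S|$ of them. ∎

We now combine the gadget with Lemma 4.1. The plan follows the constructions of ordinary lossless expanders in [CRVW, Go, CRT]. The lexicographic ordering follows [DW].

**Proposition 5.2.** Let $\eta,\gamma\in(0,1/2]$. For all large $T$ there is $G\le T^\gamma$ such that, for all large $N$, there are explicit increasing maps
$$\varphi_{j,t}:[N]\to\big[\lfloor(1+\eta)N\rfloor\big]\qquad(j\in[T],\ t\in[G])$$
under which every $S\subseteq[T]\times[N]$ with $|S|\le T^{-\gamma}N$ has at least $(1-\eta)G|S|$ neighbours.

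*Proof.* It suffices to prove the conclusion with $3\eta$ in place of $\eta$. Implied constants depend only on $\eta$ and $\gamma$. Put
$$D=\lceil(1+8/\gamma)/\eta\rceil,\quad\ell=\lceil40D/\gamma\rceil,\quad Q=\lfloor T^{\gamma/4}\rfloor,\quad k=Q^\ell,\quad m=\lceil N/k\rceil.$$
Take the maps of Lemma 4.1 with $\lambda=1/T$. For large $T$ we have $k\ge T^{9D}\ge\max(P^D,TD)$.

Assign to each $b\in[k]$ a $D$-tuple $(g_{b,i})_{i\in[D]}$ of these maps, using each of the $P^D$ tuples at most $2k/P^D$ times. Find the gadget of Lemma 5.1 by exhaustive search. Identify $[T]\times[D]$ with a subset of its first index set. Embed $[N]$ in $[k]\times[m]$ lexicographically, and define
$$\varphi_{j,(i,t)}(b,x)=\big(h_{(j,i),t}(b),\ g_{b,i}(x)\big)\in[k']\times[m'].$$
Each map is increasing in lexicographic order. For large $T$ and $N$, we have $G=DQ^2\le T^\gamma$ and $k'm'\le(1+3\eta)N$.

Fix $S$. For $y\in[m']$ let
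$$S_y=\{((j,i),b):\ g_{b,i}(x)=y\text{ for some }(j,b,x)\in S\}.$$
The maps $g_{b,i}$ are injective, so $\sum_y|S_y|=D|S|$. Let $X=\{y:|S_y|>ck/Q^2\}$. Then
$$k|X|=O(T^{\gamma/2}|S|),\qquad|X|/m=O(T^{-\gamma/2}).$$

Call $(j,b,x)\in S$ *exceptional* if $g_{b,i}(x)\in X$ for more than $\eta D$ indices $i$. We show that few elements are exceptional. Let $\mu(x)$ be the fraction of the $P$ maps that send $x$ into $X$. Injectivity gives $\sum_x\mu(x)\le|X|$.

Let $Y=\{x:\mu(x)>T^{-\gamma/4}\}$. By (7),
$$T^{-\gamma/4}|Y|\le O(T^{-\gamma/2})|Y|+T^{-1}\sqrt{|X||Y|}.$$
Thus $|Y|\le4T^{\gamma/2-2}|X|$ for large $T$. The number of elements of $S$ with $x\in Y$ is therefore at most $Tk|Y|=O(T^{\gamma-1}|S|)$.

For $x\notin Y$, the number of $b$ with more than $\eta D$ hits in $X$ is at most
$$2k\cdot2^D\mu(x)^{\eta D}\le2^{D+1}kT^{-2}\mu(x),$$
because $\eta D\ge1+8/\gamma$. Summing over $x$ and $j$ gives $O(k|X|/T)=O(T^{\gamma/2-1}|S|)$ further exceptional elements.

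For large $T$, then, at most $\eta|S|$ elements are exceptional. Hence $\sum_{y\notin X}|S_y|\ge(1-\eta)^2D|S|$. For each $y\notin X$, Lemma 5.1 gives at least $(1-\eta)Q^2|S_y|$ neighbours with second coordinate $y$. The total is at least $(1-\eta)^3G|S|$. ∎

**Proof of Theorem 4.** We may assume $\gamma\le1/2$. Put $B=\lceil2/\varepsilon\rceil$ and $N_0=N-\lfloor N/B\rfloor$, and let $T$ be a large multiple of $B$. Let $\pi_j:[N]\to[N_0]$ be the partial increasing map that deletes the points congruent to $j$ modulo $B$ and renumbers the rest.

Apply Proposition 5.2 to $N_0$ with $\eta=1/B$. For large $N$ we have $(1+\eta)N_0\le N$. Use the $d=TG$ maps $\varphi_{j,t}\circ\pi_j$. If $|S|\le N/d^{1+\gamma}$, the set of pairs $(j,\pi_j(x))$ with $x\in S$ has size $(1-\eta)T|S|\le T^{-\gamma}N_0$. It therefore has at least $(1-\eta)^2d|S|\ge(1-\varepsilon)d|S|$ neighbours. ∎

## 6. Designs for subspaces of linear dimension

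We construct a high-rate space of matrices in which every small subspace has a large row span. We then encode each column with a fixed small code, for which a violation of the design property forces a small row span.

**Lemma 6.1.** Let $\eta,\gamma\in(0,1/10)$. For all large $k$ there is $\delta>0$ such that, over every finite field $F$ with $|F|\ge k$ and for all large $w$, there are explicit subspaces $H_j\subseteq F^w$, $j\in[k]$, of codimension at most $4\eta w$, with
$$\sum_j\dim(U\cap H_j)\le k^\gamma\dim U\qquad\text{whenever }\dim U\le\delta w.$$

*Proof.* Apply Proposition 5.2 with $T=k$, exponent $\gamma/2$, and $N=\lfloor w/((1+\eta)G)\rfloor$. Put $N'=\lfloor(1+\eta)N\rfloor$ and embed $(F^{N'})^G$ in $F^w$. Take a Reed–Solomon code of length $G$, dimension at least $(1-2\eta)G$ and distance at least $2\eta G$. Let $\mathcal Y$ be the space of $G\times N$ matrices whose columns lie in this code. Writing $y_t$ for the rows of $y$, put
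$$H_j=\{(\varphi_{j,t}y_t)_{t\in[G]}:y\in\mathcal Y\}.$$
Its dimension is at least $(1-2\eta)GN\ge(1-4\eta)w$.

Fix $U$ and $j$. Consider the nonzero $y\in\mathcal Y$ whose image in $H_j$ lies in $U$, and let $S_j$ be the set of positions of their last nonzero columns. Then $|S_j|\le\dim(U\cap H_j)\le G|S_j|$. The set $S=\{(j,x):x\in S_j\}$ has size at most $k\dim U$. So for small $\delta$ it has at least $(1-\eta)G|S|$ neighbours.

Let $Z$ be the union of the leading sets of the $G$ projections of $U$ to $F^{N'}$. Then $|Z|\le G\dim U$. If $(j,x)\in S$, the corresponding column has at least $2\eta G$ nonzero entries, so $\varphi_{j,t}(x)\in Z$ for at least $2\eta G$ values of $t$.

Thus at most $(1-2\eta)G|S|$ neighbours lie outside $Z$, and $|Z|\ge\eta G|S|$. Therefore
$$\sum_j\dim(U\cap H_j)\le G|S|\le(G/\eta)\dim U\le k^\gamma\dim U.\qquad∎$$

**Lemma 6.2.** With the same quantifiers, there is an explicit space $\mathcal C_0$ of $k\times w$ matrices, of dimension at least $(1-9\eta)kw$, with the following property. For every $A\subseteq \mathcal C_0$ with $\dim A\le\delta w$, the rows of the matrices in $A$ span a space of dimension at least $k^{1-3\gamma}\dim A$.

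*Proof.* Take the spaces $H_j$ from Lemma 6.1, and divide its $\delta$ by $k$. Fix distinct $\alpha_j\in F$ for $j\in[k]$, and put $\Delta=\lfloor(1-\eta)k\rfloor$. Consider the vectors $f=\sum_{j\le\Delta}f_jx^j\in F[x]^w$ with
$$f_j\in H_j\quad(j\le\Delta),\qquad f(\alpha_j)\in H_j\quad(j\in[k]).$$
The first kind of constraint comes from [GX]. Identify $f$ with the matrix whose rows are the $f(\alpha_j)$. This gives a space $\mathcal C_0$ of dimension at least $(\Delta+1)w-8\eta kw\ge(1-9\eta)kw$.

Let $B_j\subseteq H_j$ be the space of $x^j$-coefficients of the elements of $A$ of degree at most $j$. Put $B=\sum B_j$, so that $\dim B\le\dim A$. By Lemmas 6.1 and 2.3(a),
$$\dim A=\sum_j\dim B_j\le k^\gamma\dim B\le k^\gamma\,\mathrm{rk}\,A.$$
Let $U$ be the row span, so that $\dim U\le k\dim A$. The values of $A$ at $\alpha_j$ lie in $U\cap H_j$. By Lemmas 2.3(b) and 6.1,
$$\eta k\,\mathrm{rk}\,A\le\sum_j\dim(U\cap H_j)\le k^\gamma\dim U.$$
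Hence $\dim U\ge\eta k^{1-2\gamma}\dim A\ge k^{1-3\gamma}\dim A$. ∎

The small code is a Reed–Solomon code whose evaluation points are assigned to the $n$ coordinates in all possible ways. In the next lemma it is essential that $M$ need not grow with the dimension $a$.

**Lemma 6.3.** Let $V_i$, $i\in[n]$, be subspaces of an $a$-dimensional space $Y$, with $\mathbb E_i\dim(V_i\cap U)\le\beta\dim U$ for all $U\subseteq Y$. Let $\alpha_1,\dots,\alpha_M\in F$ be distinct, let $\eta\in(0,1)$, and let $\kappa\le(1-\beta-\eta)M$ be a positive integer. For $\iota\in[n]^M$ put
$$Z_\iota=\{f\in Y[x]:\deg f<\kappa,\ f(\alpha_e)\in V_{\iota_e}\text{ for all }e\}.$$
Then $\mathbb E_\iota\dim Z_\iota\le aM\exp(-\eta^2M/2)$.

*Proof.* Impose the constraints one at a time, ignoring the degree bound. We maintain a basis $p_1,\dots,p_a$ of the $F[x]$-module of solutions, with linearly independent leading coefficients and degrees $d_1\le\dots\le d_a$. Initially all degrees are zero. The update is the standard one from rational interpolation [BL].

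Let the next constraint be $f(\alpha)\in V$. The current module contains $Y[x]$ multiplied by a polynomial that does not vanish at $\alpha$. So the values $p_l(\alpha)$ form a basis of $Y$. Let $U_l$ be the span of the first $l$ of them. Call $l$ a *pivot* if $p_l(\alpha)\notin V+U_{l-1}$.

From each non-pivot, subtract a constant linear combination of earlier pivots so that its value at $\alpha$ lies in $V$. Then multiply each pivot by $x-\alpha$. The pivot values are independent modulo $V$, so this gives a basis of the new module. Its leading coefficients are still independent. The pivot degrees rise by one and the other degrees are unchanged. Re-sort the basis by degree.

The number of pivots among the first $l$ indices is $l-\dim(V\cap U_l)$. Since $V$ is a fresh uniform choice among the $V_i$, this number has conditional mean at least $(1-\beta)l$.

Put $\Phi=\sum_l\exp(-\eta d_l)$. Its terms are nonincreasing in $l$. Summation by parts therefore shows that each step multiplies $\mathbb E\Phi$ by at most
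$$1-(1-\beta)(1-\exp(-\eta))\le\exp\big(-(1-\beta)\eta+\eta^2/2\big).$$
At the end, independence of the leading coefficients gives
$$\dim Z_\iota=\sum_l(\kappa-d_l)_+\le M\exp(\eta\kappa)\,\Phi.$$
Initially $\Phi=a$, so taking expectations proves the lemma. ∎

**Proof of Theorem 2.** The case $n=1$ is trivial. For $n\ge2$ put $\eta=\varepsilon/12$ and $\gamma=\eta^2/(12\ln n)$. Take $M$ large, and put $\kappa=\lceil(R+10\eta)M\rceil$ and $k=\kappa n^M$. Suppose first that $|F|\ge k$.

Identify a vector of $F^k$ with a tuple $(f_\iota)_{\iota\in[n]^M}$ of polynomials of degree less than $\kappa$. Encode it by placing $f_\iota(\alpha_e)$ in coordinate $\iota_e$, for all $\iota$ and $e$. Each coordinate receives $Mn^{M-1}$ field elements, and the encoding is injective with rate $\kappa/M$.

Apply this encoding to each column of the matrices in $\mathcal C_0$ from Lemma 6.2. The resulting code has $s=Mn^{M-1}w$, and its rate is at least $(1-9\eta)(R+10\eta)\ge R+\eta$.

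Suppose it is not a $(\delta w,R+\varepsilon)$-design. Take $A,V_i,\beta$ from Lemma 2.1, and put $a=\dim A$. Since $\beta<1-R-12\eta$, we have $\kappa\le(1-\beta-\eta)M$.

Each of the $w$ columns defines a linear map $A\to F^k$. Such a map is a tuple $(f_\iota)$ of polynomials with coefficients in $A^*$. The functional $f_\iota(\alpha_e)$ vanishes on $A_{\iota_e}$, so $f_\iota\in Z_\iota$.

The span of these $w$ tuples has the same dimension as the row span of $A$. Indeed, both equal the rank of the $ka\times w$ matrix obtained by stacking a basis of $A$. Lemmas 6.2 and 6.3 now give
$$a\,n^M\exp(-\eta^2M/4)\le a\,k^{1-3\gamma}\le\sum_\iota\dim Z_\iota\le a\,n^MM\exp(-\eta^2M/2).$$
This is false for large $M$.

For an arbitrary finite field, run the construction over its extension of degree $\lceil\log_2k\rceil$ and apply Lemma 2.2. The symbol length is then $w$ times a constant depending only on $n,R,\varepsilon$. Pad each symbol with a bounded number of zeros to reach every large $s$. The rate remains at least $R$. ∎

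## 7. Lossless dimension expanders

Theorem 4 and (3) already give lossless dimension expansion up to dimension $N/d^{1+\gamma}$. To reach the full range, we compose with rank condensers, in the spirit of [FG].

We use the theorem of [BY]: there is an absolute $c>0$ such that, for all large $w$, a bounded number of explicit partial increasing maps $[w]\to[w]$ jointly expand every set of size at most $w/2$ by a factor $1+c$.

Add the identity and the inverse maps to this family. If $|S|>w/2$, the complement of the neighbourhood of $S$ has no neighbour in $S$, so it has size at most $(w-|S|)/(1+c)$. Hence, for any fixed $K$ and $\eta$, compositions of bounded length expand every set $S$ to size at least $\min\{K|S|,(1-\eta)w\}$.

**Lemma 7.1.** For every $\eta\in(0,1/2)$ there is an integer $C$ such that, for every integer $K\ge2$, every field $F$ and all large $w$, there is an explicit linear map $E:F^{Kw}\to F[x]^w$, with values of degree at most $K^C$, such that
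$$\mathrm{rk}\,E(A)\ge(1-\eta)\dim A\qquad\text{whenever }\dim A\le w.$$

*Proof.* We prove the bound $(1-\eta)^3\dim A$, which suffices after rescaling $\eta$. Put $a=\dim A$.

*Step 1: reduce to $O_\eta(w)$ coordinates.* Apply Lemma 4.1 with parameter $1/2$, and call its constant $C_0\ge1$. Take $m=\lceil8C_0w/\eta\rceil$, and take $\lambda\le\eta/(8K)$ of order $1/K$. Write $v\in F^{Kw}$ as blocks $v_b\in F^w\subseteq F^m$, for $b\in[K]$.

Choose a prime $p$ between $\max(P,K)$ and twice that number. For $\sigma=(\sigma_1,\sigma_2)\in[p]^2$, put
$$i(\sigma,b)=((\sigma_1+b\sigma_2)\bmod p)\bmod P,\qquad E_\sigma(v)=\sum_bx^b\,g_{i(\sigma,b)}v_b.$$
For $b\ne b'$ and random $\sigma$, each value of $(i(\sigma,b),i(\sigma,b'))$ has probability at most $4/P^2$.

Let $S_b$ be the leading set of $\{v_b:v\in A,\ v_{b'}=0\text{ for all }b'>b\}$. Then $\sum_b|S_b|=a$. By Lemma 2.3(a) and (3),
$$\mathrm{rk}\,E_\sigma(A)\ge\Big|\bigcup_bg_{i(\sigma,b)}(S_b)\Big|.$$
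By (7), the sizes of the pairwise intersections of these sets have expected sum at most
$$4\sum_{b,b'}\Big(C_0|S_b||S_{b'}|/m+\lambda\sqrt{|S_b||S_{b'}|}\Big)\le4C_0a^2/m+4\lambda Ka\le\eta a.$$
So some $\sigma$ has $\mathrm{rk}\,E_\sigma(A)\ge(1-\eta)a$.

*Step 2: combine the seeds.* Number the seeds by integers $\sigma\in[p^2]$, and put $E_*=\sum_\sigma y^\sigma z^{\sigma^2}E_\sigma$. Given $\sigma_0$, substitute $y=z^{-2\sigma_0}$, multiply by $z^{\sigma_0^2}$, and set $z=0$. The result is $E_{\sigma_0}$. None of these operations increases rank. So the span $A'$ of $E_*(A)$ over $F'=F(x,y,z)$ has dimension between $(1-\eta)a$ and $w$.

*Step 3: reduce to $w$ coordinates.* Split the $m'$ coordinates into $O_\eta(1)$ blocks of size at most $w$. Follow each block projection by all compositions of the maps of [BY] up to a suitable bounded length. By (3), this gives $O_\eta(1)$ matrices $\Theta_i$ with $w$ rows such that, for every subspace $Z$ over any field,
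$$\dim\sum_i\Theta_iZ\ge\min\{\dim Z/\eta,\ (1-\eta)w\}.$$

Put $\Theta=\sum_it_i\Theta_i$, with new variables $t_i$. Let $A''$ be the span of $A'$ over $F'((t_i)_i)$. Let $Z$ and $I$ be the kernel and image of $\Theta$ on $A''$.

The space $A''$ has a basis independent of the $t_i$, so it is closed under $\partial/\partial t_i$. For $v\in Z$, differentiating $\Theta v=0$ gives $\Theta_iv=-\Theta(\partial v/\partial t_i)\in I$. Hence $\dim I\ge\min\{\dim Z/\eta,(1-\eta)w\}$. In either case $\dim I\ge(1-\eta)\dim A'$.

*Step 4: pass to one variable.* The map $\Theta E_*$ involves $\nu=O_\eta(1)$ variables and has total degree $K^{O_\eta(1)}$. Eliminate the variables other than $x$ one at a time. If the current total degree is at most $\Delta$, where $\Delta\ge1$, replace the next variable $y$ by $x^L$ with $L=\lceil\nu\Delta/\eta\rceil$.

Suppose this lowers the rank on $A$ from $\rho$ to $\rho-e$. Then $(y-x^L)^e$ divides a nonzero $\rho\times\rho$ minor. So $eL\le\rho\Delta$, which gives $e\le\eta\rho/\nu$. All the substitutions together therefore lose at most an $\eta$ fraction of the rank. There are boundedly many of them, so the final degree is $K^{O_\eta(1)}$. ∎

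**Proof of Theorem 3.** Put $\eta=\varepsilon/5$. Take $C\ge1$ from Lemma 7.1, and put $\gamma=1/(2C^2)$. Take $T$ large, and take $G$ from Proposition 5.2. Set
$$k=\lceil T^\gamma\rceil,\quad\Delta=(2k)^C,\quad L=\lceil\Delta/\eta\rceil,\quad d=TGL,\quad w=\lfloor N/(L+\Delta)\rfloor.$$
First consider a subspace $A\subseteq F^N$ of dimension $a\le a_0:=\lfloor w/(TG)\rfloor$.

*Compress.* For large $N$ we have $N\le(L+\Delta+1)w$. Lemma 7.1 gives $E:F^N\to F[x]^w$ of degree at most $(L+\Delta+1)^C=O_\eta(\sqrt T)\le\eta T$.

For large $T$, the prime field of $F$ has $T$ distinct monic irreducible polynomials $P_j$ of degree at most $k$. They remain pairwise coprime over $F$. Define $R_j:F^N\to F^{kw}$ by $R_j=E\bmod P_j$. By Lemma 2.3(b),
$$\sum_j\dim R_j(A)\ge(1-\eta)^2Ta.$$

*Expand.* Take $\varphi_{j,t}:F^{kw}\to F^{2kw}$ from Proposition 5.2, and put $B=\sum_{j,t}\varphi_{j,t}R_j(A)$. The set $\{(j,u):u\in\mathrm{Lead}\,R_j(A)\}$ has size at most $Ta\le w\le T^{-\gamma}kw$. By Proposition 5.2 and (3),
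$$(1-\eta)^3TGa\le\dim B\le TGa\le w.$$

*Fill the space.* Take $E':F^{2kw}\to F[x]^w$ of degree at most $\Delta$ from Lemma 7.1. Define
$$\Psi_{j,t,e}=x^e\,E'\varphi_{j,t}R_j\qquad(j\in[T],\ t\in[G],\ e\in[L]).$$
These $d$ maps take values of degree less than $L+\Delta$. Such vectors form a space of dimension $(L+\Delta)w\le N$, which we embed in $F^N$.

If some vectors are independent over $F(x)$, then their multiples by $1,x,\dots,x^{L-1}$ are independent over $F$. Therefore
$$\dim\sum\Psi_{j,t,e}(A)\ge L\cdot\mathrm{rk}\,E'(B)\ge(1-\eta)^4da.$$

If $\dim A>a_0$, apply this bound to an $a_0$-dimensional subspace of $A$. For large $N$ we have $da_0\ge Lw-d\ge(1-\eta)N$. In both cases the images span a space of dimension at least $(1-\eta)^5\min\{d\dim A,N\}$. ∎

## 8. What remains open

Theorem 1 needs $n$ large in terms of $r$, and the constant $\delta$ in Theorem 2 depends on $n$. We do not obtain a single construction with $s=O_\varepsilon(r)$ for all pairs $(n,r)$. The factor $\varepsilon^{-4}$ in Theorem 1 is larger than the $\varepsilon^{-1}$ of random codes. The decoding consequences are combinatorial; we give no new decoding algorithm.
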